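\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks \numberwithin{equation}{section}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Prescribing the Density of States]{Prescribing the Density of States of Ergodic Schr\"odinger Operators}
\author{Claude}
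\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a homeomorphism of a compact metric space and a non-atomic ergodic measure. We show that, arbitrarily close to any continuous sampling function, the density of states of the associated Schr\"odinger operators in $\ell^2(\Z)$ can be prescribed exactly. It can be any mixture of a fixed density with a positive lower semicontinuous one that has the same band masses, subject to a smallness condition in $L\log L$ of optimal order. The resulting operators have uniformly positive Lyapunov exponent and are Anderson localized. As a consequence, for a dense set of sampling functions, the integrated density of states and the Lyapunov exponent are smooth, and real analytic away from finitely many band edges. Either of them can instead be made polynomial on each band.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}

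The density of states describes how the energy levels of a stationary medium are distributed. In one dimension it determines both the spectrum and the Lyapunov exponent. Most work on it starts from a model and asks how regular this measure is. Here we start from a measure and look for a potential, generated by given base dynamics, that produces it.

Throughout, $\Omega$ is a compact metric space, $T:\Omega\to\Omega$ is a homeomorphism, and $\mu$ is a non-atomic $T$-ergodic Borel probability measure. For bounded $V:\Z\to\R$ let
$$
[H_V\psi](n)=\psi(n+1)+\psi(n-1)+V(n)\psi(n).
$$
A sampling function $w\in C(\Omega,\R)$ generates the potentials $V^w_\omega(n)=w(T^n\omega)$. Its \emph{density of states measure} $\nu_w$ is the $\mu$-average of the spectral measures of $\delta_0$, and the \emph{integrated density of states} $N_w$ is the distribution function of $\nu_w$. The almost sure spectrum and the \emph{Lyapunov exponent} satisfy
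\begin{equation}\label{e.thouless}
\Sigma_w=\supp\nu_w,\qquad L_w(E)=\int\log|E-E'|\,d\nu_w(E')\ \ge 0 .
\end{equation}
See \cite{DF22} for these facts and for the other parts of the general theory used below.

Avila and Damanik \cite{AD25} proved that for a dense set of $w$, the set $\Sigma_w$ is a finite union of non-degenerate intervals, $N_w$ and $L_w$ are $C^\infty$, and $\min L_w>0$. They also announced joint work with Fillman on Anderson localization for a dense set of $w$. For limit-periodic potentials, pure point spectrum had been shown to be dense by Damanik and Gorodetski \cite{DG16}. The measure $\nu_w$ in \cite{AD25} is the limit of infinitely many mollifications, each followed by a small uncontrolled error. The construction therefore does not identify the limit and does not give analyticity.

Exact inverse results go back to Craig \cite{C83} and P\"oschel \cite{P83}, who prescribed the eigenvalues of certain almost periodic operators at large coupling by a KAM method; see also \cite{DF18}. We obtain an exact inverse result near every continuous sampling function and over every base $(\Omega,T,\mu)$.

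\subsection{The Main Spectral Results}

\begin{theorem}\label{t.main}
Let $\tilde v\in C(\Omega,\R)$ and $\tilde\eps>0$. There are disjoint compact intervals $K_1,\dots,K_m$, whose union $K$ has interior $U$, a probability density $\rho_0\in C_c(U)$, and $\eta\in(0,1/2)$ with the following property. Let $f:U\to(0,\infty]$ be lower semicontinuous with $\int_{K_i}f=\int_{K_i}\rho_0$ for all $i$, and let $t>0$ satisfy
\begin{equation}\label{e.small}
t\int_U f\log(e+f)\,dE\le\eta .
\end{equation}
Then there is $w\in C(\Omega,\R)$ with $\|w-\tilde v\|_\infty<\tilde\eps$ such that:
\begin{itemize}
\item[{\rm (a)}] $\Sigma_w=K$;
\item[{\rm (b)}] $d\nu_w=\big((1-t)\rho_0+tf\big)\,dE$;
\item[{\rm (c)}] $\inf\{L_w(E):E\in\R\}>0$;
\item[{\rm (d)}] for $\mu$-almost every $\omega$, the operator $H_{V^w_\omega}$ has pure point spectrum with exponentially decaying eigenfunctions.
\end{itemize}
The numbers $\int_{K_i}\rho_0$ are all positive, so such $f$ and $t$ exist.
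\end{theorem}

\begin{remark}\label{r.main}
(i) The densities in (b) fill a uniform neighborhood. Take $f_1\ge0$ in $C_c(U)$, positive on $\supp\rho_0$ and with the correct masses on the $K_i$. Put $\rho_1=(1-t)\rho_0+tf_1\in C_c(U)$ with $t$ small. Then (b) covers every positive lower semicontinuous function on $U$ that has the correct masses and is uniformly close enough to $\rho_1$. No modulus of continuity is needed.
\\[2mm]
(ii) Condition \eqref{e.small} has the optimal order. Suppose that $f\le C/\delta$ puts a fixed amount of mass on an interval of small length $\delta$. The inequality in \eqref{e.thouless} at its midpoint forces $t\log(1/\delta)=O(1)$, as in \cite{CS83}, while $\int f\log(e+f)$ is comparable to $\log(1/\delta)$. Hence $\log(e+f)$ cannot be replaced by a function of smaller order of growth.
\\[2mm]
(iii) One cannot allow all $f\ge0$. This would produce gaps near $\partial K$ with a continuum of labels, whereas gap labels lie in a countable set determined by the base.
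\\[2mm]
(iv) We claim no priority for the density of (d) on its own, which was announced in \cite{AD25}. The point here is that (d) holds together with a prescribed density of states.
\\[2mm]
(v) We do not know whether lower semicontinuity can be replaced by measurability and a local lower bound.
\end{remark}

\subsection{Analytic and Polynomial Spectral Data}

\begin{theorem}\label{t.dense}
For each of the following properties there is a dense set of $w\in C(\Omega,\R)$ that have this property, have finitely many bands, and satisfy {\rm (c)} and {\rm (d)} of Theorem~\ref{t.main}:
\begin{itemize}
\item[{\rm (a)}] $N_w$ and $L_w$ are $C^\infty$ on $\R$ and real analytic on $\R\setminus\partial\Sigma_w$;
\item[{\rm (b)}] $N_w$ is piecewise linear, with finitely many pieces;
\item[{\rm (c)}] $N_w$ is a polynomial on each band;
\item[{\rm (d)}] $L_w$ is a polynomial on each band.
\end{itemize}
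\end{theorem}

Part (a) contains the main theorem of \cite{AD25}. Its domain of analyticity for $N_w$ cannot be enlarged, since $N_w$ is constant on exactly one side of a band edge.

\section{Proofs}

We first solve the inverse problem for stationary random perturbations, which form a convex set, and then replace the randomness by continuous functions on Rokhlin towers. This idea is taken from \cite{AD25}. The new task is to cancel the resulting errors exactly. Fine scales are corrected by sparse impurities with tuned eigenvalues (Section~\ref{s.imp}). This leaves finitely many directions, which are handled by duality (Section~\ref{s.span}).

\subsection{Preliminaries}

We write $\sigma(V)=\sigma(H_V)$, $S$ for the shift, and $\xi_{V,k}$ for the spectral measure of $(H_V,\delta_k)$. Norms of potentials are sup norms. Open sets, compact sets and weak convergence refer to the product topology, unless stated otherwise. A standard partition of unity argument gives the following \emph{locality principle}. If on each interval of length $\ell$ the potential $V$ is within $\tau$ of some potential with spectrum in a closed set $D$, then $\sigma(V)$ lies within $\tau+O(1/\ell)$ of $D$.

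We use two further results of Avila and Damanik.

\begin{theorem}[{\cite[Theorems 1.5 and 3.1]{AD26}}]\label{t.ad}
{\rm (a)} For a norm-dense set of $V\in\ell^\infty(\Z)$, the essential spectrum of $H_V$ is a Cantor set.

{\rm (b)} For every $k$ there are $J$ and a dense set of $V\in\R^J$ such that, for all distinct real $E_1,\dots,E_k$, the map $\R^J\to\mathrm{SL}(2,\R)^k$ given by the transfer matrices across $[1,J]$ at these energies is a submersion at $V$.
\end{theorem}

Adapting their terminology, we call the blocks in (b) \emph{$k$-malleable}. Let $\phi_E,\chi_E$ be the solutions at energy $E$ with $\phi_E(1)=\chi_E(0)=1$ and $\phi_E(0)=\chi_E(1)=0$. Up to sign, the logarithmic derivative of the transfer matrix with respect to $V(n)$ has the entries $\phi_E(n)^2$, $\phi_E(n)\chi_E(n)$, $\chi_E(n)^2$. Thus malleability says that
\begin{equation}\label{e.mall}
\phi_{E_i}^2,\ \phi_{E_i}\chi_{E_i},\ \chi_{E_i}^2\quad(1\le i\le k)\quad\text{are linearly independent on }[1,J].
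\end{equation}

\begin{lemma}\label{l.gap}
Given $M,s>0$ and $E_0\in\R$, there is $c>0$ such that for every $V$ with $\|V\|\le M$ there is $W$ with $\|W-V\|\le s$ and $\dist(E_0,\sigma(W))\ge c$. If $V$ is a stationary process, $W$ can be taken jointly stationary with it, on an extended probability space.
\end{lemma}

\begin{proof}
Let $V_0$ have a dense orbit in $[-M,M]^\Z$. Theorem~\ref{t.ad}(a) and the addition of a small constant give $W_0$ with $\|W_0-V_0\|\le s$ and $E_0\notin\sigma(W_0)$. The orbit closure of $(V_0,W_0)$ projects onto $[-M,M]^\Z$, and its elements $(V,W)$ obey $\sigma(W)\subset\sigma(W_0)$. Invariant measures lift through this factor map.
\end{proof}

\begin{lemma}\label{l.edges}
Suppose that $\sigma(V)$ is purely essential and meets each of the disjoint open intervals $I_1,\dots,I_m$, whose union contains its closed $s$-neighborhood. Then there is a finitely supported $u$ with $\|u\|<s$ and the following properties. The minimum $E_i^-$ and the maximum $E_i^+$ of $\sigma(V+u)\cap I_i$ are isolated eigenvalues, lying at least $s/4$ below and above $\sigma(V)\cap I_i$, respectively. On some finite interval, the $2m$ eigenfunctions have no zeros and have linearly independent squares.
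\end{lemma}

\begin{proof}
Choose approximate eigenvectors with disjoint finite supports for the minima and maxima of the sets $\sigma(V)\cap I_i$. Add $-s/2$ and $s/2$, respectively, on these supports. This gives the first property, which is stable under small finitely supported changes.

If one of the eigenfunctions vanishes at $n$, its eigenvalue lies in the discrete spectrum of the restriction to $(-\infty,n-1]$. A small change of the potential at $n+1$ moves the eigenvalue and does not affect this restriction, so it removes the zero. In this way we remove all zeros on $[1,J]$. A last small change makes this block $2m$-malleable, and \eqref{e.mall} applies.
\end{proof}

The next lemma is a finite-dimensional relative of the theorems of Craig and P\"oschel \cite{C83,P83}. We only need divisors of size $1/|i-j|$, and for these a commutator identity replaces the KAM iteration. For matrices indexed by a subset of $\Z$ we use the algebra norms $\|B\|_{(k)}=\sum_{l\in\Z}(1+|l|)^k\sup_i|B_{i,i+l}|$, which dominate the operator norm.

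\begin{lemma}\label{l.matrix}
Let $d\in\R^n$ satisfy $|d_i-d_j|\ge s/|i-j|$ for $i\ne j$. On the ball $\|B\|_{(2)}<s/200$ of real symmetric matrices there is a real analytic map $\Xi$ into $\R^n$ such that $\diag(d+\Xi(B))+B$ has the eigenvalues $d_1,\dots,d_n$. Moreover, $\Xi(0)=0$ and $\|\Xi(B)-\Xi(B')\|_\infty\le2\|B-B'\|$.
\end{lemma}

\begin{proof}
Let $D=\diag(d)$ and $X=\diag(1,\dots,n)$. Consider the set $\mathcal M$ of triples $(B,y,\Phi)$ with $B$ in the ball, $\Phi$ orthogonal, $(\diag(y)+B)\Phi=\Phi D$, and $\|\Phi-1\|_{(1)}\le1/4$. For such a triple put $\beta=\|B\|_{(2)}/s$ and $Y=\Phi^{t}X\Phi-X$. Then
$$
[D,Y]=\Phi^{t}[B,X]\Phi,\qquad [X,\Phi]=\Phi Y .
$$
By the first identity, the off-diagonal part $Y'$ of $Y$ obeys $\|Y'\|_{(0)}\le s^{-1}\|[D,Y]\|_{(1)}\le2\beta$. The diagonal of the second gives $\Phi_{jj}Y_{jj}=-(\Phi Y')_{jj}$, so $|Y_{jj}|\le10\beta/3$. Hence $\|[X,\Phi]\|_{(0)}\le7\beta$. Since $0\le1-\Phi_{jj}\le\sum_{i\ne j}\Phi_{ij}^2$, we obtain the improved bound $\|\Phi-1\|_{(1)}\le21\beta<1/8$.

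The derivative of the $j$-th eigenvalue with respect to $y_i$ is $\Phi_{ij}^2$. This Jacobian is within $1/2$ of the identity as an operator on $\ell^\infty$. By the implicit function theorem and the improved bound, the projection of $\mathcal M$ to the ball is a local analytic diffeomorphism, along which $\|dy\|_\infty\le2\|dB\|$. It is proper, hence a covering. The sheet through $(0,d,1)$ defines $\Xi(B)=y-d$.
\end{proof}

\subsection{The Set $K$ and Stationary Models}\label{s.models}

Since $\mu$ and all spectral quantities live on $\supp\mu$, Tietze's theorem lets us assume that $\Omega=\supp\mu$. By \cite[Theorem 1.1(a)]{AD25} there is $v$ with $\|v-\tilde v\|<\tilde\eps/2$ such that $\Sigma_v$ is a union of $m$ disjoint non-degenerate intervals. Fix $\eps<\tilde\eps/2$ so that all gaps of $\Sigma_v$ are longer than $400\eps$, and put $r_0=\eps/40$.

Apply Lemma~\ref{l.edges} with $s=r_0$ to a typical $V^v_{\omega_0}$ and the $\eps$-neighborhoods of the bands. Call the perturbation $u_0$, and let $K_i=[a_i,b_i]=[E_i^-,E_i^+]$, in increasing order. This defines $K$ and $U$. Put $m_i=\nu_v(K_i)>0$. A function on $U$ is \emph{balanced} if the vector of its integrals over the $K_i$ is a multiple of $(m_1,\dots,m_m)$.

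Let $q$ be the minimum of the polynomials $(E-b_i)(E-a_{i+1})$, $1\le i<m$, and a large positive multiple of $(E-a_1)(b_m-E)$. Then $U=\{q>0\}$, $K=\{q\ge0\}$, and $q\ge2\eps^2$ on $\Sigma_v$. Put $\fq(V)=\min_{\sigma(V)}q$. Expanding each quadratic polynomial at $(1-t)H_V+tH_{V'}$ gives
$$
\fq((1-t)V+tV')\ge(1-t)\fq(V)+t\fq(V')-t(1-t)\|V-V'\|^2\qquad(0\le t\le1).
$$
In particular, if $\|V-V^v_\omega\|\le\eps$, then
\begin{equation}\label{e.contract}
\fq((1-t)V+tV^v_\omega)\ge(1-t)\fq(V)+t\eps^2 .
\end{equation}
Suppose that $V,V'$ are within $\eps$ of $V_\omega^v$, that $\|V-V'\|\le r\le\eps$, and that $\fq(V),\fq(V')\ge\beta>0$. By these two inequalities, the path
\begin{equation}\label{e.path}
V_t=(1-s_t)\big((1-t)V+tV'\big)+s_tV^v_\omega,\qquad s_t=t(1-t)r^2/\eps^2,
\end{equation}
joins $V$ to $V'$ and obeys $\fq(V_t)\ge3\beta/4$. It stays within $2r$ of $V$ and is Lipschitz in $t$ with a uniform constant.

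\begin{definition}
A \emph{model} is a $T\times S$-invariant probability measure $P$ on the pairs $(\omega,V)$ with $\|V-V^v_\omega\|\le\eps$ whose first marginal is $\mu$. We put $\nu_P=\EE\,\xi_{V,0}$ and $\fq(P)=\min_{\supp\nu_P}q$. The model is \emph{admissible} if $\fq(P)>0$. It is \emph{regular} if, in addition, $\nu_P$ has a continuous density $\rho_P$. We write $d(P,Q)\le r$ if there is an invariant coupling $(\omega,V,V')$ of $P$ and $Q$ with $\|V-V'\|\le r$. A sampling function $w$ is identified with the law $P_w$ of $(\omega,V^w_\omega)$.
\end{definition}

We have $\sigma(V)\subset\supp\nu_P$ on $\supp P$, and $P\mapsto\nu_P$ is affine and weakly continuous. Comparison with $v\pm\eps$ shows that $\nu_P(K_i)=m_i$ for admissible $P$. By ergodic decomposition, $L_P(E)=\int\log|E-E'|\,d\nu_P(E')$ is non-negative. If $V_s$ is a jointly stationary family that is uniformly $C^1$ in $s$, and $F$ is smooth, then cyclicity of the trace per unit volume gives
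\begin{equation}\label{e.deriv}
\frac{d}{ds}\int F\,d\nu_s=\EE\Big[\dot V_s(0)\int F'\,d\xi_{V_s,0}\Big].
\end{equation}

Let $\zeta=\sum_{j\ge1}2^{-j}\upsilon_j$, where the $\upsilon_j$ are independent and uniform on $[-1,1]$. This variable has an even $C^\infty$ density with support $[-1,1]$. Let $\zeta_\bullet=(\zeta_n)_{n\in\Z}$ be further independent copies, and put $Z(n)=\zeta+\zeta_n$. Expressions such as $P+\delta Z$ denote the addition of independent noise to $V$. Adding the constant $\delta\zeta$ convolves $\nu_P$ with a smooth kernel $\kappa_\delta$. We always take noise amplitudes to be powers of $2$. Then for $\delta'<\delta$, the variable $\delta\zeta$ is the sum of $\delta'$ times a copy of $\zeta$ and an independent variable.

\begin{definition}
A \emph{seed} at $E\in K$ is a potential $V$ for which $E$ is an isolated eigenvalue and $\sigma(V)\setminus\{E\}\subset U$. A pair $(w,r)$ is \emph{good} if $w$ is admissible, $\|w-v\|+40r\le\eps$, and for each $E\in K$ there are $\omega$ and a seed $V$ at $E$ with $\|V-V^w_\omega\|<r$.
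\end{definition}

\begin{lemma}\label{l.start}
The pair $(v,r_0)$ is good.
\end{lemma}

\begin{proof}
The gradients of the eigenvalues $a_i,b_i$ of $V^v_{\omega_0}+u_0$ are the squares of the eigenfunctions, which are independent. So we can keep any one of these eigenvalues fixed and move the others into $U$. This gives seeds at the edges.

Let $E\in U$. By \eqref{e.contract} and continuity of the spectrum, there is $t\in[0,1)$ such that $V=V^v_{\omega_0}+tu_0$ has $E\in\sigma(V)\subset U$. Take $W$ from Lemma~\ref{l.gap} with $E_0=E$ and $s$ small. Then $\|(E-H_W)^{-1}\|\ge1/s$. Hence the compression of this resolvent to a large finite interval $I$ has an eigenvalue $1/x$ with $|x|\le2s$. The potential $W+x1_I$ is a seed at $E$.
\end{proof}

\begin{lemma}\label{l.glue}
For $\beta>0$ there are $\tau_0>0$ and $\ell$ with the following property. Let $\fq(w)\ge\beta$ and $M>\ell$, and let $(V_k,V_k')$ be finitely many pairs as in \eqref{e.path}. Let $B_k\subset\Omega$ be compact sets such that the $T^jB_k$, $|j|\le M$, are all disjoint, and such that $|V^w_\omega(j)-V_k(j)|<\tau_0$ for $\omega\in B_k$ and $|j|\le M$. Then there is $w'\in C(\Omega,\R)$ with $\|w'-w\|\le2r$, $\fq(w')\ge\beta/2$, and
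$$
V^{w'}_\omega(j)=V^w_\omega(j)+V_k'(j)-V_k(j)\qquad(\omega\in B_k,\ |j|\le M-\ell).
$$
\end{lemma}

\begin{proof}
The hypotheses persist on open neighborhoods $O_k$ of the $B_k$. Take $\varphi_k\in C_c(O_k,[0,1])$ equal to $1$ on $B_k$. Let $g:[-M,M]\to[0,1]$ equal $1$ for $|j|\le M-\ell$, vanish for $|j|\ge M-\ell/2$, and have slope $O(1/\ell)$. With $V_{k,t}$ the path \eqref{e.path}, set
$$
w'(T^j\omega)=w(T^j\omega)+V_{k,\varphi_k(\omega)g(j)}(j)-V_k(j)\qquad(\omega\in O_k,\ |j|\le M),
$$
and $w'=w$ elsewhere. On each interval of length $\sqrt\ell$, the potential $V^{w'}_\omega$ either equals $V^w_\omega$ or is within $\tau_0+O(\ell^{-1/2})$ of a translate of some $V_{k,t}$. Now apply locality.
\end{proof}

\begin{lemma}\label{l.realize}
Suppose that $P_{w_n}\to P$, $d(P,Q)\le r$, $\|w_n-v\|+2r\le\eps$, and $\fq(w_n),\fq(P),\fq(Q)\ge\beta>0$. Then there are $w_n'\in C(\Omega,\R)$ with $\|w_n'-w_n\|\le2r$, $\fq(w_n')\ge\beta/2$, and $P_{w_n'}\to Q$.
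\end{lemma}

\begin{proof}
Fix a large $M$ and a small $\tau<\tau_0$. Partition the space of pairs $(\omega,V)$ into finitely many $P$-continuity sets $D_a$, on each of which $T^j\omega$ and $V(j)$ vary by less than $\tau$ for $|j|\le M$. For $k=(a,b)$, let $p_k$ be the probability under the coupling that $(\omega,V)\in D_a$ and $(\omega,V')\in D_b$. If $p_k>0$, pick such a triple $(\omega_k,V_k,V_k')$ in the support of the coupling.

Since $\mu$ is non-atomic, for large $n$ there are disjoint sets $A_k$ of measure $(1-\tau)p_k$ on which $(\omega,V_\omega^{w_n})\in D_a$. The strong Rokhlin lemma \cite{Sh73} gives a tower $T^jB$, $|j|\le M$, of measure at least $1-\tau$, with $B$ independent of the $A_k$. Apply Lemma~\ref{l.glue} to compact sets $B_k\subset B\cap A_k$ of almost the same measure.

Up to an error that tends to zero weakly as $M\to\infty$ and $\tau\to0$, the resulting model is the average of the shifts by $|j|\le M$ of $\sum_kp_k\delta_{(\omega_k,V_k')}$. Since $Q$ is invariant, this average tends to $Q$. A diagonal choice of $M$ and $\tau$ completes the proof.
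\end{proof}

We measure densities with the Lorentz norm
$$
\|f\|_*=\int_0^\infty\Lambda(|\{|f|>x\}|)\,dx,\qquad\Lambda(s)=s\log(e|K|/s),
$$
which is one of the standard norms on $L\log L(K)$; see \cite{BS88}. It obeys $\|f\|_1\le\|f\|_*\le|K|\,\|f\|_\infty$ and the dominated convergence theorem. For probability densities, $\|f\|_*\le C_K\int f\log(e+f)$.

\begin{definition}
Let $\cF$ be the cone of balanced $f\ge0$ on $U$ with $\|f\|_*<\infty$ that agree almost everywhere with a lower semicontinuous function. Let $\cC(Q,r)\subset\cF$ be the convex cone of all $x\rho_P$ with $x\ge0$, $P$ regular, and $d(P,Q)\le r$. Let $\overline\cC(Q,r)$ be the convex cone of $f\in\cF$ for which there are $\rho\in\cC(Q,r)$ with $\rho\le f$ and $\|f-\rho\|_*$ arbitrarily small. We call $f$ \emph{interior} to $\overline\cC(Q,r)$ if for each balanced $h\in C_c(U)$ there is $x>0$ with $f-xh\in\overline\cC(Q,r)$.
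\end{definition}

\subsection{Impurity Bands}\label{s.imp}

The next proposition says that every element of $\cF$ can be approximately produced, at the price of a side effect taken from a finite list.

\begin{prop}\label{p.imp}
Let $(w,r)$ be good and $0<r'\le r$. There are finitely many open sets $\cO_j$ of potentials and a regular model $P^1$, with $d(P^1,w)\le3r$ and $P^1(\cO_j)>0$ for all $j$, such that the following hold.

{\rm (a)} If $w'$ is admissible, $\|w'-v\|+40r'\le\eps$, and $P_{w'}(\cO_j)>0$ for all $j$, then $(w',r')$ is good.

{\rm (b)} For each $p_0>0$ there are finitely many $h_i\in\cF\cap C_c(U)$ with this property. Let $Q$ be admissible, with $d(Q,v)\le\eps-r'$ and $Q(\cO_j)\ge p_0$ for all $j$. Then for each $f\in\cF$ with $\|f\|_*\le1$ there are $i$ and $\rho\in\cC(Q,r')$ with
\begin{equation}\label{e.imp}
f+h_i-\rho\in\cF,\qquad\|f+h_i-\rho\|_*\le1/4 .
\end{equation}
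\end{prop}

\begin{proof}
In Steps 1--4 we fix $E_0\in K$.

\smallskip
\emph{Step 1: Choice of constants.} Take a seed $V^*$ at $E_0$ with $\|V^*-V^w_\omega\|<r$ and normalized eigenfunction $\psi$. After a translation, $\psi(0)\ne0$. We make $V^*$ $2$-malleable on $[1,J]$ by a small change, and restore the eigenvalue $E_0$ by a small change at $0$. Choose a small $t^\circ\ne0$ so that $V^\circ=V^*+t^\circ\delta_0$ has spectrum in $U\setminus\{E_0\}$. Choose $r''\le r'/10$ so that the closed $3r''$-neighborhood of $\sigma(V^\circ)$ also lies in this set.

By \eqref{e.contract} and Lemma~\ref{l.gap} there is a compact $D\subset U\setminus\{E_0\}$ with the following property. Every $V$ with $\fq(V)\ge0$ that is within $\eps$ of some $V^v_{\omega'}$ can be replaced by $W$ with
\begin{equation}\label{e.W}
\|W-V\|\le2r'',\qquad\sigma(W)\subset D,
\end{equation}
and for a model this can be done in a stationary way. Enlarge $D$ to contain $\sigma(V^*)\setminus\{E_0\}$ and the above neighborhood of $\sigma(V^\circ)$. Take $c\le r''$ with $\dist(D,\{E_0\}\cup\partial K)\ge10c$.

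View $\theta\in\C^J$ as a potential on $[1,J]$, and put
$$
u(z,\theta)=\frac1{(z-H_{V^*+\theta})^{-1}(0,0)}=t^\circ+\frac1{(z-H_{V^\circ+\theta})^{-1}(0,0)} .
$$
Decrease $c$ and choose $\theta_0\ll c$ so that $u$ is holomorphic, with $|\psi(0)^2\partial_zu-1|<1/10$, for $|z-E_0|\le3c$ and $\|\theta\|\le2\theta_0$. Its zero $z=\lambda(\theta)$ continues the eigenvalue $E_0$. For real $\theta$ we have $\nabla\lambda=\psi_\theta^2$, the square of the normalized eigenfunction.

Let $\phi_E,\chi_E$ be the solutions for $V^*+\theta$. Let $E$ range over the energies in a fixed compact neighborhood of $K$ with $|E-E_0|\ge c$. If $\theta_0$ is small, \eqref{e.mall} and compactness show that $\psi_\theta^2,\phi_E^2,\phi_E\chi_E,\chi_E^2$ are independent on $[1,J]$. Hence there are smooth $X(\theta,E),Y(\theta,E)\in\R^J$ whose scalar products with these four vectors are
\begin{equation}\label{e.XY}
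(1,0,0,0)\ \text{ for }X,\qquad(0,0,0,1)\ \text{ for }Y .
\end{equation}
In Steps 2--4, the constants $C,c'$ and those in $O(\cdot)$ depend only on the choices made so far. We will choose a small $\tau_1>0$, and then a large $N$ and a small $\delta>0$. Put
$$
\cO=\{V:|V(n)-V^*(n)|<r''\text{ for }|n|\le2N\}.
$$

\smallskip
\emph{Step 2: An effective matrix.} Let $V,W$ be as in \eqref{e.W}. Let $\cI=\{x_j\}$ be a set of sites, indexed by a subset of $\Z$, with $S^{x_j}V\in\cO$ and $|x_i-x_j|\ge\ell|i-j|$, where $\ell>4N$. Replace $W$ on each interval $x_j+[-N,N]$ by the translate of $V^*+\theta+t_j\delta_0$, and call the resulting operator $H$. Let $H^\circ$ be the operator obtained when all $t_j=t^\circ$. Apply locality with intervals of length $N/2$. For real $\theta$ and real $|t_j|\le\tau_1$, it gives
\begin{equation}\label{e.spec}
\sigma(H^\circ)\subset D+[-\tfrac c2,\tfrac c2],\qquad\sigma(H)\subset(D\cup\{E_0\})+[-\tfrac c2,\tfrac c2].
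\end{equation}
By the Combes--Thomas estimate, the functions
$$
u_j(z,\theta)=t^\circ+1/(z-H^\circ)^{-1}(x_j,x_j)
$$
equal $u+O(e^{-c'N})$ on the complex domain of Step~1. Together with the resolvent identity, the same estimate shows that $G(z)=\big((z-H)^{-1}(x_i,x_j)\big)_{i,j}$ obeys
$$
G(z)^{-1}=\diag(u_j(z,\theta)-t_j)+O(e^{-c'\ell})\quad\text{in }\|\cdot\|_{(2)} .
$$
For complex $y=(y_j)$ with $\|y\|_\infty<3\delta$, set
\begin{equation}\label{e.t}
t_j=u_j(\lambda(\theta)+y_j,\theta),\qquad M_k=\frac1{2\pi i}\oint_{|z-E_0|=2c}(z-\lambda(\theta))^kG(z)\,dz .
\end{equation}
By the residue theorem, $M_k=\diag(y_j^k/\partial_zu_j)+O(e^{-c'\ell})$ for $k=0,1$, with $\partial_zu_j$ evaluated at $\lambda(\theta)+y_j$. So $M_0$ is close to the scalar $\psi(0)^2$, and $M_0^{-1/2}$ is given by a power series. Thus
\begin{equation}\label{e.A}
A:=M_0^{-1/2}M_1M_0^{-1/2}=\diag(y)+B(y,\theta),\qquad\|B\|_{(2)}\le Ce^{-c'\ell},
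\end{equation}
with $B$ holomorphic in $(y,\theta)$ and real symmetric for real arguments.

For real parameters, let $\Pi$ be the spectral projection of $H$ onto $[E_0-c,E_0+c]$, and let $\iota:\ell^2(\cI)\to\ell^2(\Z)$ be the inclusion. Then $M_k=\iota^*(H-\lambda(\theta))^k\Pi\iota$, so $\Pi\iota M_0^{-1/2}$ is an isometry into the range of $\Pi$. It is onto. Indeed, if $\varphi$ in this range vanishes on $\cI$, then $\|(H^\circ-E_0)\varphi\|=\|(H-E_0)\varphi\|\le c\|\varphi\|$, and $\varphi=0$ by \eqref{e.spec}. Hence the part of $H$ near $E_0$ is unitarily equivalent to $\lambda(\theta)+A$, and the equivalence commutes with translations.

\smallskip
\emph{Step 3: Tuning the eigenvalues.} Let $O\subset U\cap(E_0-\delta,E_0+\delta)$ be a finite union of compact intervals, of measure $s>0$. Let $\mathsf q$ be the quantile function of normalized Lebesgue measure on $O$, and put $d_j=\mathsf q(j\sqrt2\bmod1)-E_0$. The points $E_0+d_j$ are equidistributed in $O$, and $|d_i-d_j|\ge s/(4|i-j|)$. Take
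\begin{equation}\label{e.ell}
\ell=\lceil C_1\log(e|K|/s)\rceil,
\end{equation}
where $C_1$ is large depending on $\tau_1,N,\delta$, but not on $O$.

Let $Q$ be as in (b), with $Q(\cO)\ge p_0$, and extend it by $W$. Choose a coset of $\ell\Z$ uniformly at random, and consider its points $x$ with $S^xV\in\cO$. Almost surely this set is empty or unbounded in both directions. Enumerate it increasingly as $(x_j)$, with an offset that is uniformly random modulo $2n$. Keep the $x_j$ with $j\equiv1,\dots,n\pmod{2n}$. This defines a stationary set $\cI$ of density $p=Q(\cO)/(2\ell)$, divided into blocks of $n$ sites.

On each block impose the equation $y=d+\Xi(B_{\rm block}(y,\theta))$. Here $d=(d_1,\dots,d_n)$, the map $\Xi$ comes from Lemma~\ref{l.matrix}, and $B_{\rm block}$ is the corresponding diagonal block of $B$. By \eqref{e.A}, \eqref{e.ell} and the Cauchy estimates, the right-hand sides define a contraction of the real ball $\|y\|_\infty\le2\delta$. Its fixed point $y(\theta)$, for real $\|\theta\|\le\theta_0$, is unique and hence stationary. It is $C^1$ in $\theta$, with derivative $O(e^{-c'\ell})$. Since $u(\lambda(\theta),\theta)\equiv0$, formula \eqref{e.t} gives
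\begin{equation}\label{e.tsmall}
|t_j|+\|\nabla_\theta t_j\|\le C(\delta+e^{-c'N}+e^{-c'\ell})\le\tau_1 ,
\end{equation}
by our choice of $N$ and $\delta$.

Now add the constant $E_0-\lambda(\theta)$ to the potential, and choose $\theta$ at random with a fixed density $\varphi\in C_c^\infty(\{\|\theta\|<\theta_0\})$. The resulting model is within $5r''$ of $Q$. Indices in distinct blocks differ by more than $n$, so $A$ is within $1/n$ in operator norm of its block diagonal part. Each block has the eigenvalues $d_1,\dots,d_n$. By Step~2 and cyclicity of the trace per unit volume, the density of states of our model is therefore
\begin{equation}\label{e.split}
p\,\sigma_n+R .
\end{equation}
Here $\sigma_n$ is a probability measure supported within $1/n$ of $O$, and $\sigma_n\to s^{-1}1_O\,dE$ weakly as $n\to\infty$. The measure $R\ge0$ is supported in $D+[-c,c]$.

\smallskip
\emph{Step 4: The remaining spectrum.} We claim that $R$ has a density, and that
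\begin{equation}\label{e.rest}
\|R-R_0\|_\infty\le C\tau_1p\quad\text{for some $R_0$ with }\|R_0\|_\infty+\mathrm{Lip}(R_0)\le C .
\end{equation}
The argument is a variant of Wegner's \cite{W81}. Let $N_\theta$ be the integrated density of states of $H$ for fixed $\theta$. Write $E=x+\lambda(\theta)-E_0$, and put
$$
\mathcal N(\theta,x)=N_\theta(E),\qquad\mathcal N^0(\theta,x)=N_0(E).
$$
The potentials for $\theta$ and $0$ differ on a set of density at most $(J+1)p$. Hence $|\mathcal N-\mathcal N^0|\le(J+1)p$. Let $\bar\xi_k$ be the expectation of $1_{0\in\cI}$ times the spectral measure of $(H,\delta_k)$. Multiplying by $d\theta$, we view it as a measure in $(\theta,x)$. By \eqref{e.deriv} and \eqref{e.tsmall}, in the sense of distributions,
$$
\partial_{\theta_k}\mathcal N=\psi_\theta(k)^2\,\partial_x\mathcal N-\bar\xi_k+O(\tau_1)\,\bar\xi_0\qquad(1\le k\le J).
$$
On the event $0\in\cI$ we have $\delta_k=\phi_H(k)\delta_1+\chi_H(k)\delta_0$, where $\phi_E(k),\chi_E(k)$ are the non-random polynomials in $E$ from Step~1. So \eqref{e.XY} yields $\sum X_k\bar\xi_k=0$ and $\sum Y_k\bar\xi_k=\bar\xi_0$. Also $Y\cdot\nabla_\theta\mathcal N^0=0$. For $x$ near $K$ with $|x-E_0|>2c$ it follows that
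$$
Y\cdot\nabla_\theta(\mathcal N-\mathcal N^0)=-(1+O(\tau_1))\,\bar\xi_0,\qquad X\cdot\nabla_\theta\mathcal N=\partial_x\mathcal N+O(\tau_1)\,\bar\xi_0 .
$$
Multiply by $\varphi$ and integrate by parts in $\theta$. The first identity shows that the $x$-marginal of $\varphi\bar\xi_0$ has density at most $Cp$. The second then gives
$$
R(x)=-\int\dv_\theta(\varphi X)\,\mathcal N(\theta,x)\,d\theta+O(\tau_1p).
$$
In particular $\int\varphi\,\partial_x\mathcal N\,d\theta\le C$. The same bound holds for a fixed bump function that equals $1$ on $\supp\varphi$. Hence the last displayed integral has $x$-derivative bounded by $C$. Multiplying it by a fixed cutoff equal to $1$ on $D+[-c,c]$ proves \eqref{e.rest}.

\smallskip
\emph{Step 5: Conclusion.} Let $\tau>0$ be small, depending only on $K$ and the $m_i$. For each $E_0$ choose $\tau_1$ so that $C\tau_1\le\tau$ in \eqref{e.rest}, and then choose $N$ and $\delta$. Cover $K$ by finitely many of the intervals $(E_0-\delta,E_0+\delta)$. The corresponding sets $\cO$ are the $\cO_j$.

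For each of the finitely many seeds $V^*$, move $V^*$ slightly towards $V^v_\omega$, so that $\fq>0$ by \eqref{e.contract}. Apply Lemma~\ref{l.glue} to $V^w_\omega$ and this potential, with a base consisting of one non-periodic point close to $\omega$. We obtain an admissible function within $2r$ of $w$ for which the event $\cO$ is a non-empty open subset of $\Omega$, and so has positive measure. Averaging these models and adding a small multiple of $\zeta$ gives $P^1$.

For (a), take $V=V^{w'}_{\omega'}\in\cO$ and $E\in K$ with $|E-E_0|<\delta$. Use Step~2 with $\cI=\{0\}$, $\theta=0$ and $t_0=u_0(E,0)$, where $u_0$ now denotes the function attached to this single site. Then $E$ is the only spectral point near $E_0$, and \eqref{e.spec} shows that we have a seed at $E$ within $r'/2$ of $V$.

For (b), approximate $f$ from below by a finite sum $\sum_{k\ge1}x1_{\{f>kx\}}$ with $x$ small. The level sets are open, and $\sum_kx\Lambda(|\{f>kx\}|)\le\|f\|_*\le1$. Up to finitely many points, split each level set into disjoint open pieces, at most one for each covering interval. In each piece choose $O$ as in Step~3 of almost full measure $s$. Multiply \eqref{e.split} by $(1-\beta)s/p$ and convolve with $\kappa_\beta$, where $\beta$ is small and then $n$ is large. The result lies in $\cC(Q,r')$. Its first part lies below the indicator function of the piece and approximates it in $\|\cdot\|_*$. By \eqref{e.ell},
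$$
s/p\le4C_1\Lambda(s)/p_0 .
$$
Summing, we obtain $\rho=f'+h\in\cC(Q,r')$ with $0\le f'\le f$ and $\|f-f'\|_*\le\tau$. The function $h\ge0$ is continuous and supported in a fixed compact subset of $U$. By \eqref{e.rest}, it is uniformly within $\tau$ of a function whose sup norm and Lipschitz constant are bounded independently of $f$ and $Q$.

By the Arzel\`a--Ascoli theorem, there are finitely many $h_i\ge0$ in $C_c(U)$ such that each such $h$ obeys $0\le h_i-h\le6\tau$ for some $i$. Then $f+h_i-\rho\ge0$ has norm at most $(1+6|K|)\tau$. Discard the $h_i$ that are never used. Since $f$ and $\rho$ are balanced, each remaining $h_i$ can be balanced by adding a non-negative element of $C_c(U)$ of norm at most $C'\tau$, where $C'$ depends only on $K$ and the $m_i$. For small $\tau$ this proves \eqref{e.imp}.
\end{proof}

\subsection{The Linear Span of the Densities}\label{s.span}

\begin{lemma}\label{l.span}
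Let $(w,r)$ be good, let $h\in C_c(U)$ be balanced, and let $\tau>0$. Then there is $b\in\cC(w,6r)-\cC(w,6r)$ with $h\le b\le h+\tau$.
\end{lemma}

\begin{proof}
Proposition~\ref{p.imp}(b), with $r'=r$ and $Q=P^1$, gives functions $h_i$ for which \eqref{e.imp} holds with $\rho\in\cC(w,4r)$. Let $U'\Subset U$ consist of one open interval in each $K_i$, and let it contain $\Sigma_w$ and the supports of $h$ and the $h_i$. Let $\mathcal A$ be the space of $F\in C^\infty(U')$ such that $\int F\,d\nu_Q=0$ whenever $d(Q,w)<5r$ and $\supp\nu_Q\subset U'$. We first show that every $F\in\mathcal A$ is locally constant.

\smallskip
\emph{Step 1: $\mathcal A$ is finite-dimensional.} Suppose that $F\in\mathcal A$ annihilates all $h_i$. Let $U''\Subset U'$ be open and contain their supports. Let $x<\infty$ be the supremum of $|\int Ff|$ over all $f\in\cF$ that vanish off $U''$ and have $\|f\|_*\le1$. In \eqref{e.imp}, $\rho$ also vanishes off $U''$, so $\int Ff=\int F(f+h_i-\rho)$. Hence $x\le x/4$, that is, $x=0$. As $U''$ is arbitrary, $F$ is locally constant. Thus $\dim\mathcal A<\infty$.

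Adding constants to the potential shows that $\mathcal A$ is invariant under differentiation. So for $F\in\mathcal A$, the function $g=F'$ agrees on the $i$-th component of $U'$ with an exponential polynomial $g_i$. In particular, $g_i$ is entire.

\smallskip
\emph{Step 2: A pointwise identity.} Let $Q=P_w+\beta\zeta_\bullet$ with $\beta$ small. Apply \eqref{e.deriv} to $V_s(n)=V(n)+s\int g\,d\xi_{V,n}$ at $s=0$. This gives $\EE(\int g\,d\xi_{V,0})^2=0$. By continuity and stationarity,
\begin{equation}\label{e.zero}
\int g\,d\xi_{V,n}=0\quad\text{for all $n$ and $\omega$, whenever }\|V-V^w_\omega\|<\beta .
\end{equation}

\smallskip
\emph{Step 3: Analytic continuation.} Choose $V$ in this ball by Lemma~\ref{l.edges}, applied to a typical $V_\omega^w$ and the components of $U'$. Let $n$ lie in the finite interval given there, and put $\mathcal G(z)=(z-H_V)^{-1}(n,n)$. This function has poles at all $E_i^\pm$. It decreases from $+\infty$ to $-\infty$ on $(E_i^+,E_{i+1}^-)$. For $s\in\R$ and $1\le i<m$, let $z_i(s)$ be the solution of $\mathcal G(z)=s$ in this interval. For $s\ne0$, let $z_\infty(s)$ be the solution outside $[E_1^-,E_m^+]$.

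The Green function of $V+s^{-1}\delta_n$ at $(n,n)$ is $s\mathcal G/(s-\mathcal G)$. So its spectral measure has atoms of mass $c_i(s)=-s^2/\mathcal G'(z_i(s))$ at these points, and is otherwise carried by $\bigcup[E_i^-,E_i^+]$. The contribution of the latter set to \eqref{e.zero} is
$$
\mathcal R(s)=\sum_{k=1}^m\frac1{2\pi i}\oint g_k(z)\frac{s\,\mathcal G(z)}{s-\mathcal G(z)}\,dz,
$$
where the $k$-th contour tightly surrounds $[E_k^-,E_k^+]$. Since $\mathcal G$ has poles at the endpoints and is non-real off $\R$, fixed contours serve for all $s$ in any bounded interval. Hence $\mathcal R$ is real analytic on $\R$, and $\mathcal R(0)=0$. For large $|s|$, \eqref{e.zero} reads
\begin{align*}
\mathcal R+\sum_{i<m}c_i\,g_i(z_i)+c_\infty\,g_m(z_\infty)&=0\qquad(s>0),\\
\mathcal R+\sum_{i<m}c_i\,g_{i+1}(z_i)+c_\infty\,g_1(z_\infty)&=0\qquad(s<0).
\end{align*}
By analyticity, these identities hold on the full half-lines.

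Near $s=0$, the function $z_\infty(s)=1/s+O(1)$ is meromorphic and $c_\infty(s)\to1$. The other terms are holomorphic and vanish at $0$. Hence the entire functions $g_m$ and $g_1$ tend to $0$ at complex infinity, so they vanish. Both identities now extend to all $s\in\R$. Subtract them and let $s\to+\infty$ to get
$$
\sum_{i<m}(g_i-g_{i+1})(E_i^+)\,\psi_i(n)^2=0,
$$
where $\psi_i$ is the normalized eigenfunction for $E_i^+$. The $\psi_i^2$ are independent, so $g_i(E_i^+)=g_{i+1}(E_i^+)$. The same holds after adding a small constant to $V$. Therefore $g_i=g_{i+1}$, all $g_i$ vanish, and $F$ is locally constant.

\smallskip
\emph{Step 4: Duality.} Suppose that a finite signed measure on $U'$ annihilates all elements of $\cC(w,6r)$ supported in $U'$. For small $\beta$, its convolution with $\kappa_\beta$ belongs to the space $\mathcal A$ of a slightly smaller $U'$. So the measure has a locally constant density. It annihilates $\nu_w*\kappa_\beta$, and hence every balanced function supported in $U'$. By the Hahn--Banach theorem, $h$ is a uniform limit of elements of $\cC(w,6r)-\cC(w,6r)$ supported in $U'$.

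Apply the same conclusion to a balanced function that is positive on $\overline{U'}$. It shows that some element of $\cC(w,6r)$ is positive on $\overline{U'}$. Adding a small multiple of it to a close enough approximation of $h$ gives $b$.
\end{proof}

\subsection{The Inductive Step}

Fix a probability density $\rho^*\in\cF$ that is bounded away from zero on compact subsets of $U$.

\begin{definition}
A \emph{stage} is a tuple $(w,r,P,\alpha)$ in which $(w,r)$ is good, $P=P_w+\delta Z$ is admissible with $2\delta\le r$, $\alpha\in(0,1)$, and $\rho^*-\alpha\rho_P$ is interior to $\overline\cC(w,6r)$. We write $P^\flat=P_w+\delta\zeta_\bullet$, which is an ergodic model.
\end{definition}

By the Wegner estimate, $\nu_{P^\flat}$ has density at most $C/\delta$, so $L_{P^\flat}$ is continuous. It is positive almost everywhere by Kotani theory \cite{S83}, since $P^\flat$ is non-deterministic. Hence $L_P=L_{P^\flat}*\kappa_\delta$ obeys
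\begin{equation}\label{e.Lpos}
\min L_P>0,\qquad\min L_P\ge\min L_{P^\flat}.
\end{equation}

\begin{prop}\label{p.step}
Let $(w,r,P,\alpha)$ be a stage, $0<r'\le r/10$, and $\alpha'\in(0,1)$. Then there are stages $(w_n,r',P_n,\alpha')$, $n\ge1$, with a common noise amplitude $\delta'$, such that $\|w_n-w\|\le28r$, $\min L_{P_n^\flat}\ge\alpha^2\min L_P$, and $P_n$ converges weakly to a model $\bar P\ge\alpha P$.
\end{prop}

\begin{proof}
Write $\cC=\cC(w,6r)$. Note that $\rho^*\in\overline\cC$.

\smallskip
\emph{Step 1: Reserving impurity sites.} Take $P^1$ and $\cO_j$ from Proposition~\ref{p.imp}. Choose $x_1>0$ with $\rho^*-\alpha\rho_P-2x_1\rho_{P^1}\in\overline\cC$. Let $h_i$ be the functions associated with $p_0=\frac12x_1\min_jP^1(\cO_j)$.

\smallskip
\emph{Step 2: Reserving compensation for the $h_i$.} Lemma~\ref{l.span} gives $\tilde h_i\in\cC-\cC$ slightly above $h_i$. Take $\rho^\circ\in\cC$ slightly below $\rho^*$, and put
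$$
\lambda_i^\circ=\frac{\int\tilde h_i}{\int\rho^\circ},\qquad e_i=\lambda_i^\circ\rho^\circ-\tilde h_i\in\cC-\cC,\qquad\lambda_i=\lambda_i^\circ+c,
$$
with $c>0$ small. Then $\int e_i=0$, and if the approximations are close enough,
\begin{equation}\label{e.comp}
\lambda_i\rho^*-h_i-e_i\ge c\rho^*,\qquad\|\lambda_i\rho^*-h_i-e_i\|_*<1/4 .
\end{equation}
Each $e_i$ is a positive multiple of $\rho_{Q''}-\rho_{Q'}$ for regular models $Q',Q''$ within $6r$ of $w$. Join each of them to $P_w$ by \eqref{e.path}, discretize, and add a small multiple of $\zeta$ to the intermediate models. This gives regular models $Q^0=Q',Q^1,\dots,Q^k=Q''$ within $13r$ of $w$, with consecutive distances at most $r'/10$. The averages of $Q^0,\dots,Q^{k-1}$ and of $Q^1,\dots,Q^k$ are within $r'/10$ of each other, and their densities differ by $(\rho_{Q''}-\rho_{Q'})/k$. Mixing over $i$, we obtain regular models $P^2,Q_i$ and $c_1>0$ with
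$$
d(P^2,w)\le13r,\qquad d(Q_i,P^2)\le r'/10,\qquad\rho_{Q_i}=\rho_{P^2}+c_1e_i .
$$
Choose $x_2>0$ with $\rho^*-\alpha\rho_P-2x_2\rho_{P^2}\in\overline\cC$. Put $c_0=c_1x_2$, and choose $y>0$ with
\begin{equation}\label{e.y}
1-2y/c_0\ge\alpha'(1+y+2y\max_i\lambda_i).
\end{equation}

\smallskip
\emph{Step 3: The bulk.} By convexity, $\rho^*-\alpha\rho_P-x_1\rho_{P^1}-x_2\rho_{P^2}\in\overline\cC$. Approximate it from below by $x_3\rho_{P^3}\in\cC$. Let $\tilde P$ be the normalization of $\alpha P+x_1P^1+x_2P^2+x_3P^3$, whose total mass is at most $1$. For a close enough approximation there are $y'\in(0,y)$ and $c_2>0$ with
\begin{equation}\label{e.bulk}
(1+y')\rho^*-\rho_{\tilde P}\ge c_2\rho^*,\qquad\|(1+y')\rho^*-\rho_{\tilde P}\|_*<y .
\end{equation}
The models $\tilde Q_i=\tilde P+x_2(Q_i-P^2)$ are within $r'/10$ of $\tilde P$ and have densities $\rho_{\tilde P}+c_0e_i$. Choose $\beta>0$ such that $\fq\ge2\beta$ for $w$, $\tilde P$ and all $\tilde Q_i$.

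\smallskip
\emph{Step 4: Passing to sampling functions.} Add $\beta_1\zeta+\beta_2\zeta_\bullet$, with $\beta_2\ll\beta_1\ll1$, to the components $P^1,P^2,P^3$ of $\tilde P$. The new model $\bar P$ satisfies $\bar P\ge\alpha P$, and its density is uniformly as close to $\rho_{\tilde P}$ as we wish. For every small $\delta'$ we can write $\bar P=P^\circ+\delta'Z$, where
$$
\fq(P^\circ)\ge\beta,\quad d(P^\circ,w)\le14r,\quad d(P^\circ,\tilde Q_i)\le r'/5,\quad P^\circ(\cO_j)>p_0 .
$$
Lemma~\ref{l.realize}, applied to the constant sequence $w$, gives $w_n$ with $\|w_n-w\|\le28r$ and $P_{w_n}\to P^\circ$. A second application gives $w_{n,i}$ with $\|w_{n,i}-w_n\|\le2r'/5$ and $P_{w_{n,i}}\to\tilde Q_i$. Set
$$
P_n=P_{w_n}+\delta'Z,\qquad e_{n,i}=(\nu_{w_{n,i}}*\kappa_{\delta'}-\rho_{P_n})/c_0 .
$$
Then $P_n\to\bar P$. For small $\delta'$, all these densities are supported in $\{q\ge\beta/8\}$, where $\rho^*$ is bounded below, and
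\begin{equation}\label{e.adjust}
\rho_{P_n},\ \rho_{P_n}+c_0e_{n,i}\in\cC(w_n,r').
\end{equation}
Convolution with $\kappa_{\delta'}$ turns weak convergence into uniform convergence. So if $\beta_1,\beta_2,\delta'$ are small and then $n$ is large, the functions in \eqref{e.comp} and \eqref{e.bulk} remain in $\cF$, with the same norm bounds, when $e_i,\rho_{\tilde P}$ are replaced by $e_{n,i},\rho_{P_n}$. Also $P_{w_n}(\cO_j)\ge p_0$ for large $n$. Thus $(w_n,r')$ is good, and Proposition~\ref{p.imp}(b) applies to $Q=P_{w_n}$.

\smallskip
\emph{Step 5: Cancelling the error.} Let $h\in C_c(U)$ be balanced. For small $x>0$, the function $f_0=(1+y')\rho^*-\rho_{P_n}-xh$ lies in $\cF$ and has norm at most $y$. Put $y_k=2^{-k}y$. Given $f_k\in\cF$ with $\|f_k\|_*\le y_k$, apply \eqref{e.imp} to $f_k/y_k$. This gives $i=i_k$ and $\rho_k\in\cC(w_n,r')$ such that
$$
f_{k+1}:=(f_k+y_kh_i-\rho_k)+y_k(\lambda_i\rho^*-h_i-e_{n,i})
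$$
lies in $\cF$ and has norm at most $y_{k+1}$. Let $\lambda=1+y'+\sum_ky_k\lambda_{i_k}$. Summing over $k<l$ gives
\begin{align*}
\lambda\rho^*-\Big(1-\frac{2y}{c_0}\Big)\rho_{P_n}-xh
&=\Big[\frac{2y}{c_0}\rho_{P_n}+\sum_{k<l}(\rho_k+y_ke_{n,i_k})\Big]\\
&\qquad+\Big[f_l+\sum_{k\ge l}y_k\lambda_{i_k}\rho^*\Big].
\end{align*}
The first bracket lies in $\cC(w_n,r')$ by \eqref{e.adjust}. The second is non-negative and tends to $0$ in norm. So the left-hand side lies in $\overline\cC(w_n,r')$. By \eqref{e.y}, so does $\rho^*-\alpha'\rho_{P_n}-(x/\lambda)h$. Hence $(w_n,r',P_n,\alpha')$ is a stage for all large $n$.

\smallskip
\emph{Step 6: Lyapunov exponents.} The measures $\nu_{P_n^\flat}$ have uniformly bounded densities and converge weakly. So $L_{P_n^\flat}$ converges uniformly to $L_{P^\circ+\delta'\zeta_\bullet}$. The other components of this mixture contribute non-negative terms, so the limit is at least $\alpha$ times the convolution of $L_{P^\flat}$ with the law of a partial sum of the series for $\delta\zeta$. As $\delta'\to0$, this convolution tends uniformly to $L_P$. By \eqref{e.Lpos}, $\min L_{P_n^\flat}\ge\alpha^2\min L_P$ if $\delta'$ is small and $n$ is large. Discard the initial terms of the sequence.
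\end{proof}

\subsection{Localization}

For a model $P$, let $\hat P$ be the law of $(V,E)$ when $V$ has law $P$ and $E$ has conditional law $\xi_{V,0}$. The map $P\mapsto\hat P$ is weakly continuous. Let $\mathcal E(R,\gamma)$ be the set of $(V,E)$ for which $H_V$ has a normalized eigenfunction at $E$ with $|\psi(n)|\le e^{-\gamma|n|}$ for $|n|\ge R$. This set is closed, because such $\psi$ lie in a compact subset of $\ell^2(\Z)$. The next lemma is a uniform version of the spectral averaging argument of Kotani and Simon--Wolff \cite{K86,SW86}.

\begin{lemma}\label{l.loc}
For $\gamma>0$ there is $C_\gamma$ with the following property. Let $P=P_w+\delta Z$ and $P_n=P_{w_n}+\delta'Z$ be admissible. Suppose that $\min L_{P^\flat}\ge4\gamma$ and $P_n\to\bar P\ge(1-\beta)P$, where $0<\beta<1$.

{\rm (a)} There is $R\ge1$ with $\hat P_n(\mathcal E(R,\gamma))\ge1-C_\gamma\beta$ for all large $n$.

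{\rm (b)} If $R'\ge1$ and $0<\gamma'<\gamma''\le\gamma$, then for all large $n$,
$$
\hat P_n(\mathcal E(R',\gamma'))\ge\hat P(\mathcal E(R',\gamma''))-C_\gamma\beta .
$$
The constant $C_\gamma$ does not depend on $\delta$ or $\delta'$.
\end{lemma}

\begin{proof}
(a) Let $m_+$ be the Weyl function of $V$ on $[1,\infty)$. For Lebesgue almost every $E$, let $\psi^+$ be the solution with $\psi^+(0)=1$ and $\psi^+(1)=-m_+(E+i0)$. Put $\Psi(n)=(\psi^+(n),\psi^+(n+1))$ and
$$
F_\ell(V,E)=\Big(\frac1\ell\log\frac{\|\Psi(\ell)\|}{\|\Psi(0)\|}+4\gamma\Big)_+,\qquad G_\ell(V)=\int_KF_\ell(V,E)\,dE .
$$
These depend only on $V|_{[1,\infty)}$. The bound on one-step transfer matrices gives $F_\ell\le C_0$, uniformly in $\ell$.

By the theorems of Oseledets and Fubini, for $P$-almost every $V$ and almost every $E$, the solution $\psi^+$ is real and decays at rate at least $4\gamma$. Hence $G_\ell\to0$ almost surely. Moreover, $G_\ell$ is continuous at each such $V$. Indeed, if $V_k\to V$, the Cayley transforms of the Weyl functions are Schur functions converging locally uniformly to an inner function. They then converge in $H^2$, so their boundary values converge in measure.

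Given $\tau>0$, we can therefore choose $\ell$ so that the interior of $\{G_\ell<\tau\}$ has $P$-measure greater than $1-\beta$. Let $\mathsf b$ be the indicator function of $\{G_\ell\ge\tau\}$. Then $\int\mathsf b\,dP_n\le3\beta$ for large $n$, and $F_\ell\le C_0\mathsf b+(1-\mathsf b)F_\ell$.

Apply the maximal ergodic inequality for $S^\ell$ to both terms. Some Birkhoff average of $C_0\mathsf b$ exceeds $\gamma$ only on a set of $V$ of $P_n$-measure at most $3C_0\beta/\gamma$. Some Birkhoff average of $(1-\mathsf b)F_\ell$ exceeds $\gamma$ only on a set of $(V,E)$ of $P_n\times\mathrm{Leb}$ measure at most $\tau/\gamma$. We add to the latter set the null set where these quantities are undefined. It does not depend on $V(0)$, whose conditional density is at most $C/\delta'$. The spectral averaging formula $\int\xi_{V+x\delta_0,0}\,dx=\mathrm{Leb}$ bounds its $\hat P_n$-measure by $C\tau/(\gamma\delta')$. We choose $\tau$ to make this less than $\beta$.

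Outside these two sets, $\|\Psi(k)\|\le C_\ell e^{-3\gamma k}\|\Psi(0)\|$ for all $k\ge0$. The same argument applies on the left half-line. For $\hat P_n$-almost every $(V,E)$ there is a non-zero polynomially bounded solution. Off the exceptional sets, constancy of the Wronskian makes it proportional to both decaying solutions. This proves (a), with $R$ determined by $C_\ell$.

(b) Let $\mathcal B$ be the set of $(V,E)\in\mathcal E(R,\gamma)$ whose eigenfunction has $|\psi(k)|\ge e^{-\gamma'|k|}$ for some $R'\le|k|\le R$. It is closed. Since eigenvalues are simple, it is disjoint from $\mathcal E(R',\gamma'')$. Hence
$$
\limsup_n\hat P_n(\mathcal B)\le\beta+1-\hat P(\mathcal E(R',\gamma'')).
$$
As $\mathcal E(R,\gamma)\setminus\mathcal B\subset\mathcal E(R',\gamma')$, part (b) follows from (a) after increasing $C_\gamma$.
\end{proof}

\subsection{Proofs of the Theorems}

\begin{proof}[Proof of Theorem~\ref{t.main}]
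The set $K$ was chosen in Section~\ref{s.models}. Write $\cC=\cC(v,6r_0)$. By Lemma~\ref{l.start}, we can apply Proposition~\ref{p.imp}(b) to $(v,r_0)$ with $r'=r_0$ and $Q=P^1$. By Lemma~\ref{l.span}, there are $\tilde h_i\in\cC-\cC$ with $\tilde h_i\ge h_i$ and $\|\tilde h_i-h_i\|_*\le1/4$. Choose a non-zero $\rho_0'\in\cC$ with $\rho_0'-2\tilde h_i\in\cC$ for all $i$.

Let $f_0\in\cF$ with $\|f_0\|_*\le1$. Iterating \eqref{e.imp} gives $\varrho_k\in\cC$ and indices $i_k$ such that
$$
f_{k+1}=f_k+2^{-k}\tilde h_{i_k}-\varrho_k\in\cF,\qquad\|f_{k+1}\|_*\le2^{-k-1}.
$$
Then
$$
\rho_0'+f_0-f_l=\Big(\rho_0'-\sum_{k<l}2^{-k}\tilde h_{i_k}\Big)+\sum_{k<l}\varrho_k\in\cC ,
$$
and so $\rho_0'+f_0\in\overline\cC$.

Put $\rho_0=\rho_0'/\int\rho_0'$, whose band masses are the $m_i$. Choose $\eta<1/2$ so that \eqref{e.small} implies $t\|f\|_*<(1-t)/\int\rho_0'$. Let $f,t$ be as in the theorem, and put $\rho^*=(1-t)\rho_0+tf$. Since $f$ is bounded below on compact subsets of $U$, we have $\rho^*-h\in\overline\cC$ for all small balanced continuous $h$ supported in any given compact subset. Hence $(v,r_0,P_0,\alpha_0)$ is a stage for $P_0=P_v+\delta Z$, if $\delta$ and $\alpha_0$ are small.

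Starting from $w_0=v$, apply Proposition~\ref{p.step} repeatedly, each time selecting a late term of the sequence. We obtain stages $(w_k,r_k,P_k,\alpha_k)$ with $r_k=10^{-k}r_0$ and $\alpha_k=1-2^{-k}$ for $k\ge1$. Once $P_1$ is chosen, put
$$
4\gamma=\min L_{P_1^\flat}\prod_{k\ge1}\alpha_k^2>0,\qquad\gamma_k=\gamma\,(2^{-1}+2^{-k}).
$$
By \eqref{e.Lpos}, $\min L_{P_k}\ge\min L_{P_k^\flat}\ge4\gamma$ for all $k\ge1$. By Lemma~\ref{l.loc}, we can select $P_{k+1}$ and $R_k$ so that
\begin{align*}
\hat P_{k+1}(\mathcal E(R_k,\gamma_{k+1}))&\ge1-C_\gamma2^{-k},\\
\hat P_{k+1}(\mathcal E(R_j,\gamma_{k+1}))&\ge\hat P_k(\mathcal E(R_j,\gamma_k))-C_\gamma2^{-k}\qquad(1\le j<k).
\end{align*}

The $w_k$ converge uniformly to a continuous $w$ with $\|w-v\|\le\eps$, so $\|w-\tilde v\|<\tilde\eps$. Moreover $P_k\to P_w$. Since $\alpha_k\rho_{P_k}\le\rho^*$ and $\alpha_k\to1$, we have $\rho_{P_k}\to\rho^*$ in $L^1$. This proves (b), and (a) follows. The logarithmic potential is upper semicontinuous under weak convergence, so $L_w\ge4\gamma$. This is (c).

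Finally, the sets $\mathcal E(R_j,\gamma/2)$ are closed, so
$$
\hat P_w(\mathcal E(R_j,\gamma/2))\ge1-C_\gamma2^{1-j}\qquad(j\ge1).
$$
Thus for almost every $\omega$, the spectral measure of $\delta_0$ is carried by eigenvalues whose eigenfunctions are $O(e^{-\gamma|n|/2})$. By invariance of $\mu$, the same holds for every $\delta_n$. This proves (d).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.dense}]
By Remark~\ref{r.main}(i), it suffices to approximate $\rho_1\in C_c(U)$ uniformly by suitable positive densities with band masses $m_i$. For (b), use positive step functions, taking the smaller value at each jump, and normalize on each band.

For the other parts, let $\varpi$ be a weight that is continuous on $K$ and positive on $U$. By Weierstrass' theorem, $\rho_1/\varpi$ is a uniform limit of positive polynomials on each band. Normalizing the masses changes the approximation only slightly. The choice $\varpi=1$ gives (c).

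For (a), take $\varpi(E)=\exp(-1/((E-a_i)(b_i-E)))$ on $K_i$. The density is then $C^\infty$ on $\R$ and analytic off $\partial K$. Both properties pass to its primitive $N_w$ and to its convolution $L_w$ with $\log|\cdot|$.

For (d), let $\mathcal D(z)=\prod_i(z-a_i)(z-b_i)$ and $\varpi=\sqrt{|\mathcal D|}$. Use a density $\rho=\varpi|p|$, where $p$ is a single polynomial with sign $(-1)^{m-i}$ on $K_i$. The masses are $m$ independent linear conditions on $p$, so they can be corrected by a small change of $p$. The function $p\sqrt{\mathcal D}$ is holomorphic off $K$, with boundary values $\pm i\rho$ on $K$. Therefore
$$
\int\frac{\rho(E')\,dE'}{z-E'}+\pi p(z)\sqrt{\mathcal D(z)}
$$
extends to an entire function of polynomial growth, that is, to a polynomial. Its real part on $U$ is $L_w'$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD25} A.\ Avila, D.\ Damanik, Dense phenomena for ergodic Schr\"odinger operators: I. Spectrum, integrated density of states, and Lyapunov exponent, arXiv:2506.14259.

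\bibitem{AD26} A.\ Avila, D.\ Damanik, Pure point spectrum is generic, arXiv:2606.12121.

\bibitem{BS88} C.\ Bennett, R.\ Sharpley, \emph{Interpolation of Operators}, Academic Press, 1988.

\bibitem{C83} W.\ Craig, Pure point spectrum for discrete almost periodic Schr\"odinger operators, \emph{Comm.\ Math.\ Phys.} \textbf{88} (1983), 113--131.

\bibitem{CS83} W.\ Craig, B.\ Simon, Subharmonicity of the Lyaponov index, \emph{Duke Math.\ J.} \textbf{50} (1983), 551--560.

\bibitem{DF18} D.\ Damanik, J.\ Fillman, Limit-periodic Schr\"odinger operators with Lipschitz continuous IDS, arXiv:1801.01867.

\bibitem{DF22} D.\ Damanik, J.\ Fillman, \emph{One-Dimensional Ergodic Schr\"odinger Operators, I. General Theory}, Graduate Studies in Mathematics \textbf{221}, American Mathematical Society, 2022.

\bibitem{DG16} D.\ Damanik, A.\ Gorodetski, An extension of the Kunz--Souillard approach to localization in one dimension and applications to almost-periodic Schr\"odinger operators, \emph{Adv.\ Math.} \textbf{297} (2016), 149--173.

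\bibitem{K86} S.\ Kotani, Lyapunov exponents and spectra for one-dimensional random Schr\"odinger operators, \emph{Contemp.\ Math.} \textbf{50} (1986), 277--286.

\bibitem{P83} J.\ P\"oschel, Examples of discrete Schr\"odinger operators with pure point spectrum, \emph{Comm.\ Math.\ Phys.} \textbf{88} (1983), 447--463.

\bibitem{Sh73} P.\ Shields, \emph{The Theory of Bernoulli Shifts}, University of Chicago Press, 1973.

\bibitem{S83} B.\ Simon, Kotani theory for one dimensional stochastic Jacobi matrices, \emph{Comm.\ Math.\ Phys.} \textbf{89} (1983), 227--234.

\bibitem{SW86} B.\ Simon, T.\ Wolff, Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians, \emph{Comm.\ Pure Appl.\ Math.} \textbf{39} (1986), 75--90.

\bibitem{W81} F.\ Wegner, Bounds on the density of states in disordered systems, \emph{Z.\ Phys.\ B} \textbf{44} (1981), 9--15.

\end{thebibliography}

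\end{document}
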